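\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\su}{\subseteq}
\newcommand{\tw}{\widetilde{\omega}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Inj}{\mathrm{Inj}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\fr}{\mathrm{free}}
\newcommand{\imJ}{\operatorname{Im}J}

\begin{document}

\title[Embeddings of Hypersurfaces and Multiple Points]
{Embeddings of Hypersurfaces \\ and $r$-Fold Points of Regular Homotopies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a closed connected $n$-manifold. The $r$-fold points of a generic
regular homotopy between two embeddings $F\to\R^{n+1}$ form a closed manifold.
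For $n=2$ and $r=4$ its bordism class is the quadruple point invariant of
Max--Banchoff and Nowik. We show that this class can be non-zero if and only
if $r$ is a prime power. For each prime power $r$ we obtain regularly homotopic
embeddings for which it is non-zero on every generic regular homotopy joining
them. In homotopy theoretic terms, the $r$th James--Hopf invariant is
non-trivial on the stable homotopy groups of spheres precisely when $r$ is a
prime power.
\end{abstract}

\maketitle

\section{Introduction}\label{A}

Given a closed connected $n$-manifold $F$ and regularly homotopic embeddings
$e,e':F\to\R^{n+1}$, we ask which multiple points are forced on a regular
homotopy from $e$ to $e'$. For $n=2$ the basic obstruction is the parity of the
number of quadruple points. Max and Banchoff [MB] showed that this number is
odd for a sphere eversion. Nowik showed that its parity depends only on the two
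ends of the homotopy [N1], and computed it for all pairs of embeddings [N2].
For general $n$ and $r\geq 2$, the $r$-fold points of a generic regular
homotopy $H_t$ form a closed manifold of dimension $n+2-r$, whose normal bundle
is described by the $r$ sheets passing through it. Its bordism class will be
denoted $q_r(H_t)$.

We determine for which $r$ this gives an obstruction: \emph{it does if and only
if $r$ is a prime power.} For each prime power $r$ there are infinitely many
$n$ such that every embedding $e:F^n\to\R^{n+1}$ is regularly homotopic to some
reparametrization $e\circ g$, with $q_r\neq 0$ for all generic regular
homotopies between the two (Theorem \ref{main}). Behind this is the
corresponding statement for closed immersed hypersurfaces, that is, for the
James--Hopf invariants $j_r$ of the stable stems $\pi^s_m$
(Theorem \ref{hopf}). It follows that there is no prime $p$ for which the
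$p$-torsion of $\pi^s_*$ can be represented by hypersurfaces of bounded
multiplicity.

The invariant $j_r$ was known to be non-zero when $r$ is prime, by the
Kahn--Priddy theorem ([KP], see also [Ko]), and when $r=4$, by Freedman's work
on quadruple points [F]. We know of no earlier result of this kind for any
other $r$. The classical way of studying $j_r$ is through characteristic
numbers [AE], and there the results point in the opposite direction. Eccles [E]
showed that an oriented hypersurface in $\R^{m+1}$ can have an odd number of
$(m+1)$-fold points only if $m=0,1,3$. So the literal analogue of Nowik's
invariant vanishes for $n>2$. By the recent preprint [O] on the conjectures of
Curtis and Eccles, all mod 2 characteristic numbers of all multiple point
manifolds of oriented hypersurfaces vanish for $m>7$. The vanishing of $j_r$
when $r$ is not a prime power is a standard transfer argument, included for
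completeness.

Our starting point is Segal's construction of operations on stable cohomotopy
from operations on finite sets ([S2], see also [G]). For $r=p^h$ we single out
an operation $\Psi_h$, a multiple of which factors through $j_r$, and which for
$h\geq 2$ kills the image of $J$. We then show that $\Psi_h$ is non-trivial,
using Morava $E$-theory of height $h$. The idea that periodic self maps make
an unstable operation stable is due to Bousfield [B] and Kuhn [Ku], and the
M\"obius inversion in Section \ref{D} is a linear form of Rezk's formula for
the logarithm [R]. The effect of the Bousfield--Kuhn functor on $j_p$ was
computed by Wang [W]. Since we use the periodicity theorem, our dimensions $n$
are not explicit.

\section{Operations on Coverings}\label{B}

In this section $X$ is a finite complex and $\omega(X)$ is the ring of stable
maps $X_+\to S^0$. If $X$ is pointed then $\tw(X)$ is the reduced group, so
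$\tw(S^m)=\pi^s_m$. For a finite group $W$ acting trivially on $X$, we write
$\omega_W(X)$ for the equivariant stable cohomotopy ring. Its elements are
represented by families, parametrized by $X$, of equivariant self maps of
representation spheres. The ring $\omega_W(\mathrm{point})$ is the Burnside
ring $A(W)$ of virtual finite $W$-sets. An element $z\in A(W)$ is determined by
the numbers of fixed points $|z^K|$ of the subgroups $K\su W$.

A \emph{$W$-covering} is a finite covering $Y\to X$ with a fibrewise action of
$W$. The fibrewise Pontryagin--Thom construction assigns to it a class
$[Y]\in\omega_W(X)$. Transfer from a subgroup corresponds to induction of
coverings. We will use the Barratt--Priddy--Quillen theorem, in its equivariant
form ([BP], [S1], [GM]):

\begin{thm}\label{bpq}
The functor $\omega_W$ is represented by the group completion of
$\coprod_S B\Aut_W(S)$, where $S$ runs over the isomorphism classes of finite
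$W$-sets. The class $[Y]$ is given by the classifying map of $Y$.
\end{thm}

By an \emph{operation} we mean a natural transformation of functors of $X$.

\begin{lemma}\label{det}
\begin{enumerate}
\item A functor from finite $W$-sets to finite sets which preserves disjoint
unions induces an additive operation $\omega_W\to\omega$. On coverings it is
given by applying the functor to each fibre.
\item If $E$ is a spectrum, then an additive operation $\omega_W\to E^0$ which
vanishes on all $W$-coverings is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part is the functoriality of group completion. For the second, by
additivity it is enough to consider maps from $X$ to the base component $Z$ of
the representing space. On these the operation is given by a class
$\zeta\in E^0(Z)$, since $Z$ is a countable complex. By the group completion
theorem, a telescope of the spaces $B\Aut_W(S)$ maps to $Z$ by a homology
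equivalence, and so by a stable equivalence. This map represents
$Y\mapsto [Y]-[X\times S]$. Thus any map $X\to Z$ factors stably through a
finite subcomplex of some $B\Aut_W(S)$, and there $\zeta$ vanishes.
\end{proof}

Taking the $W$-fold smash power of a family of self maps of a sphere defines
the \emph{norm} $N_W:\omega(X)\to\omega_W(X)$. It has two standard properties:
\begin{enumerate}
\item[(a)] $N_W[Y]=[\Map(W,Y)]$, where $\Map$ is taken fibrewise.
\item[(b)] $N_W(x+y)-N_W(x)-N_W(y)$ is a sum of transfers from proper subgroups.
\end{enumerate}
For (b), expand the smash power of a wedge of two spheres. The summands are
indexed by the subsets of $W$, and only $\emptyset$ and $W$ are fixed by $W$.

Fix a prime $p$. For $h\geq 1$ let $W_h=(\Z/p)^h$ and
$$z_h=\prod_K\big(p-[W_h/K]\big)\in A(W_h),$$
the product being over all subgroups of index $p$. Then $|z_h^K|=0$ for every
proper subgroup $K$, and so $z_h$ restricts to zero on every proper subgroup.
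The number $c_h=|z_h^{W_h}|$ is a power of $p$, and $z_h^2=c_hz_h$.

\begin{dfn}\label{psi}
For a $W_h$-set $S$ let $S_\fr$ be the union of its free orbits. Let
$\lambda_h:\omega_{W_h}\to\omega$ be the additive operation induced by
$S\mapsto S_\fr\times_{W_h}z_h$ (a difference of two functors). We define
$$\Psi_h=\lambda_h\circ N_{W_h}:\ \omega(X)\to\omega(X).$$
\end{dfn}

In the rest of this section we write $W$ for $W_h$.

\begin{lemma}\label{add}
The operation $\lambda_h$ vanishes on transfers from proper subgroups, and on
classes inflated from a quotient $W/K$ with $K\neq 0$. In particular $\Psi_h$
is additive.
\end{lemma}

\begin{proof}
By Lemma \ref{det} the first statement may be checked on coverings. If $S$ is a
$K$-set then $(W\times_KS)_\fr\times_Wz_h=S_\fr\times_Kz_h$. For $K\neq W$ the
positive and negative parts of $z_h$ are isomorphic $K$-sets, so this is zero.
An inflated set has no free orbits. Additivity of $\Psi_h$ now follows from (b).
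\end{proof}

Let a group $G$ act on a finite free $W$-set $I$, commuting with $W$. On each
$G$-invariant $W$-orbit $O$ it acts through a homomorphism $\beta_O:G\to W$,
and we have
\begin{equation}\label{count}
|(I\times_Wz_h)^G|=\sum_O|z_h^{\beta_O(G)}|
=c_h\cdot\#\{O:\ \beta_O\text{ is onto}\}.
\end{equation}

\begin{lemma}\label{inj}
For any finite covering $Y\to X$,
$$\Psi_h[Y]=[\Inj(W,Y)\times_Wz_h],$$
where $\Inj(W,Y)$ is the covering of injective maps from $W$ to the fibres.
\end{lemma}

\begin{proof}
A covering of degree $l$ is associated to a principal $\Sigma_l$-bundle and the
set $S=\{1,\dots,l\}$. Let $I$ be the set of non-injective elements of
$\Map(W,S)_\fr$. By (a) it is enough to show that $I\times_Wz_h=0$ in
$A(\Sigma_l)$. Let $G\su\Sigma_l$, and suppose $f\in I$ lies in an invariant
orbit $O$ with $\beta_O$ onto. Then every translate of $f$ has the form
$\gamma\circ f$ with $\gamma\in G$. Choose $w\neq w'$ with $f(w)=f(w')$. It
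follows that $f(w+v)=f(w'+v)$ for all $v\in W$. So $w-w'$ stabilizes $f$, a
contradiction. By \eqref{count} all fixed point numbers vanish.
\end{proof}

A map $\xi:X\to SO(l)$ is a family of self maps of $S^l$, and so defines a class
$\langle\xi\rangle\in\omega(X)$. The homomorphism $J:\pi_m(SO)\to\pi^s_m$ is
given by $J(\xi)=\langle\xi\rangle-1$. From now on $m>0$.

\begin{lemma}\label{killJ}
If $h\geq 2$ then $\Psi_h$ vanishes on $\imJ\su\pi^s_m$.
\end{lemma}

\begin{proof}
The class $N_W\langle\xi\rangle$ is given by the linear maps $\xi\otimes 1$ of
$\R^l\otimes\R[W]$. Decompose $\R[W]$ into irreducible representations $U_i$.
Then $N_W\langle\xi\rangle=\prod(1+y_i)$, where $1+y_i$ is given by
$\xi\otimes1$ on $\R^l\otimes U_i$ and $y_i$ is reduced. Products of reduced
classes on a sphere vanish, so $N_W\langle\xi\rangle=1+\sum y_i$. Since $W$ is
abelian and not cyclic, each $U_i$ has a non-trivial kernel, and so each $y_i$
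is inflated from a proper quotient. Lemma \ref{add} gives
$\Psi_h\langle\xi\rangle=0$ and $\Psi_h(1)=0$.
\end{proof}

The next lemma is a version of Segal's proof of the Kahn--Priddy theorem [S2].

\begin{lemma}\label{kp}
$\Psi_1$ is an automorphism of the $p$-torsion subgroup of $\pi^s_m$.
\end{lemma}

\begin{proof}
Here $W=\Z/p$ and $z_1=p-[W]$, and a $W$-set $S$ is the disjoint union of
$S_\fr$ and $S^W$. So by Lemma \ref{det},
$\lambda_1=p\kappa-\mathrm{res}+\mathrm{fix}$, where $\kappa$ is induced by
$S\mapsto S_\fr/W$, res forgets the action, and fix restricts to fixed points.
For $\alpha\in\tw(S^m)$ we have $\mathrm{fix}\,N_W(\alpha)=\alpha$, while
$\mathrm{res}\,N_W(\alpha)$ is the cup power $\alpha^p=0$. Thus
$\Psi_1=1+p\,\kappa N_W$ on $\pi^s_m$. The operation $\kappa N_W$ preserves $0$,
and so it induces an endomorphism of $\pi^s_m$. It follows that $\Psi_1-1$ is
nilpotent on the $p$-torsion.
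\end{proof}

\section{Statement of Main Result}\label{C}

An \emph{$r$-fold point} of a map is a point with at least $r$ preimages. We
always assume $r\geq2$. Let $f:M\to\R^{m+k}$, $k\geq1$, be an immersion of a
closed $m$-manifold with framed normal bundle. (For $k=1$ the framing amounts
to an orientation of $M$.) It has a framed bordism class $[f]\in\pi^s_m$, and
every class arises in this way. If $f$ is self-transverse, then
$$\Delta_r(f)=\{T\su M:\ |T|=r,\ f(T)\text{ is a single point}\}$$
is a closed manifold immersed in $\R^{m+k}$. It carries an $r$-fold covering
with fibre $T$, and its normal bundle is the bundle associated to this covering
and to $k\rho$, where $\rho$ is the permutation representation of $\Sigma_r$.
Let $D^k_r$ be the Thom space of $k\rho$ over $B\Sigma_r$. We obtain a bordism
class $[\Delta_r(f)]\in\pi^s_{m+k}(D^k_r)$.

For a connected pointed complex $Z$, the space $QZ=\Omega^\infty\Sigma^\infty Z$
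is modelled by the finite subsets of $\R^\infty$ with labels in $Z$, a point
disappearing when its label is the base point. The \emph{James--Hopf map}
$j_r:QS^k\to QD^k_r$ sends a labelled configuration to the configuration of all
its $r$-element subconfigurations, each regarded as a label in $D^k_r$. It
induces homomorphisms
$$j_r:\pi^s_m\to\pi^s_{m+k}(D^k_r).$$
Their geometric meaning was found by Koschorke and Sanderson [KS]:

\begin{thm}\label{ks}
If $f$ is self-transverse then $[\Delta_r(f)]=j_r[f]$.
\end{thm}

Having no $r$-fold points is an open condition on immersions of a closed
manifold. So $j_r[f]=0$ for every $f$ without $r$-fold points, self-transverse
or not.

Now let $F$ be a closed connected oriented $n$-manifold. For an embedding
$e:F\to\R^{n+1}$ we denote by $M^0(e)$, as in [N2], the compact region bounded
by $e(F)$. Let $H_t$ ($0\leq t\leq1$) be a regular homotopy between embeddings
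$e$ and $e'$, stationary near $t=0,1$. Its \emph{track} is the immersion
$(x,t)\mapsto(H_t(x),t)$ of $F\times[0,1]$ into $\R^{n+2}$, and we call $H_t$
\emph{generic} if the track is self-transverse. Adding the caps
$M^0(e)\times0$ and $M^0(e')\times1$ and rounding corners, we obtain a closed
oriented immersed hypersurface $\widehat H$ with the same multiple points as
the track.

\begin{dfn}\label{qr}
We put $\alpha(H_t)=[\widehat H]\in\pi^s_{n+1}$, and for generic $H_t$,
$$q_r(H_t)=[\Delta_r(\widehat H)]=j_r\,\alpha(H_t)\in\pi^s_{n+2}(D^1_r).$$
\end{dfn}

If $r=n+2$ then this group is $\Z/2$, and $q_r(H_t)$ is the parity of the number
of $r$-fold points. In particular for $n=2$, $q_4$ is the invariant $q$ of [N1]
and [N2].

We call a set of positive integers \emph{syndetic} if it is infinite and the
gaps between consecutive elements are bounded. We will prove:

\begin{thm}\label{main}
\begin{enumerate}
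\item If $r$ is not a prime power, then $q_r(H_t)=0$ for every generic regular
homotopy between embeddings, in every dimension.
\item Let $r$ be a power of the prime $p$ and let $a\geq1$. Then the following
holds for a syndetic set of dimensions $n$. For every closed connected
$n$-manifold $F$ and every embedding $e:F\to\R^{n+1}$, there is a
diffeomorphism $g:F\to F$, supported in a disc, such that:
\begin{enumerate}
\item $e$ and $e\circ g$ are regularly homotopic.
\item For every generic regular homotopy $H_t$ between them, the order of
$q_r(H_t)$ is divisible by $p^a$.
\item Every regular homotopy between them has an $r$-fold point.
\end{enumerate}
\end{enumerate}
\end{thm}

By the Alexander trick, $e$ and $e\circ g$ are isotopic through topological
embeddings. Note that part (1) concerns the invariant only. It does not assert
that the $r$-fold points can be removed.

Theorem \ref{main} will be deduced from:

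\begin{thm}\label{hopf}
Fix the codimension $k\geq1$.
\begin{enumerate}
\item If $r$ is not a prime power then $j_r$ vanishes on $\pi^s_m$ for all $m$.
\item Let $r$ be a power of the prime $p$ and let $a\geq1$. For a syndetic set
of $m$ there is a $p$-torsion class $\alpha\in\pi^s_m$ such that
$$j_r(N\alpha+\beta)\neq0$$
for every $\beta\in\imJ$ and every integer $N$ not divisible by $p^a$.
\end{enumerate}
\end{thm}

\begin{cor}\label{unb}
For every prime $p$ and every $r$ there is a $p$-torsion class in $\pi^s_*$ such
that every oriented immersed hypersurface representing it has an $r$-fold point.
\end{cor}

\section{M\"obius Inversion and Periodic Complexes}\label{D}

We fix $p$ and $h\geq 1$. This section is devoted to proving:

\begin{prop}\label{big}
For every $a$, the set of $m$ for which $p^a\Psi_h$ is non-zero on the
$p$-torsion of $\pi^s_m$ is syndetic.
\end{prop}

Let $E$ be Morava $E$-theory of height $h$ at $p$. It is an even periodic ring
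spectrum, and $E^0$ is a power series ring in $u_1,\dots,u_{h-1}$ over the Witt
vectors of $\mathbb{F}_{p^h}$, with maximal ideal $\mm=(p,u_1,\dots,u_{h-1})$.
We denote by $\iota$ the unit map $\omega(X)\to E^0(X)$, and also the map
$\omega_W(X)\to E^0(X\times BW)$ given by the Borel construction. Let
$\Lambda=\Z_p^h$. We will need the following three facts.

\begin{enumerate}
\item[(E1)] ([HKR], [St].) If $G$ is a symmetric group or a finite abelian
group, then $E^*(BG)$ is finitely generated and free over $E^*$, and is
concentrated in even degrees. The ring $R_j=E^0(BW_j)$ is
$E^0[[x_1,\dots,x_j]]/([p](x_1),\dots,[p](x_j))$. So
$E^0(X\times BW_j)=E^0(X)\otimes_{E^0}R_j$, and the augmentation ideal of $R_j$
is nilpotent modulo $\mm R_j$.

\item[(E2)] ([HKR, Theorems C and D].) There is a faithfully flat
$E^0\otimes\mathbb{Q}$-algebra $L$ such that each homomorphism $\gamma$ from
$\Lambda$ to a finite group $G$ defines an $E^0$-algebra map
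$\chi_\gamma:E^0(BG)\to L$, naturally in $G$. Together these maps identify
$L\otimes_{E^0}E^0(BG)$ with the ring of conjugation invariant functions
$\mathrm{Hom}(\Lambda,G)\to L$. If $S$ is a finite $G$-set then
$\chi_\gamma(\iota[S])=|S^{\gamma(\Lambda)}|$.

\item[(E3)] (The periodicity theorem and generalized Moore spectra, [HS].) For
arbitrarily large $i_0$ there is a finite spectrum $P$ of type $h$ with $2^h$
cells such that
$$E_*(P)=E_*/(p^{i_0},u_1^{i_1},\dots,u_{h-1}^{i_{h-1}})$$
for some positive $i_1,\dots,i_{h-1}$, generated by the bottom cell $S^0\to P$.
Every finite spectrum of type $h$ has a self map of positive degree which is an
isomorphism in the Morava $K$-theory $K(h)$, and hence in $E$-cohomology.
\end{enumerate}

Let $\mathrm{Tr}:R_j\to E^0$ be the trace of the finite free algebra $R_j$. By
(E2) it equals $\sum_\beta\chi_\beta$, the sum being over all
$\beta:\Lambda\to W_j$.

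\begin{dfn}\label{T}
For $1\leq j\leq h$ we define $T_j:\omega(X)\to E^0(X)$ by
$$T_j(x)=(1\otimes\mathrm{Tr})\,\iota\big(z_j\cdot N_{W_j}(x)\big).$$
\end{dfn}

By Frobenius reciprocity $z_j$ annihilates transfers from proper subgroups, and
so $T_j$ is an additive operation.

\begin{lemma}\label{mob}
There are integers $d,d_0,d_1,\dots,d_h$, with $d_0\neq0$, such that
$$d\cdot\iota\Psi_h=d_0\,\iota+\sum_{j=1}^hd_jT_j$$
as operations $\omega\to E^0$.
\end{lemma}

\begin{proof}
By Lemma \ref{det} it is enough to find one such identity which holds on all
coverings. On a covering of degree $l$, each of the operations is pulled back
from a class in $E^0(B\Sigma_l)$, obtained by applying the same construction to
the $\Sigma_l$-set $S=\{1,\dots,l\}$. By (E1) and (E2) these classes are
determined by their characters. So let $\Lambda$ act on $S$ via some
$\gamma:\Lambda\to\Sigma_l$. For $0\leq j\leq h$ put
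$$\sigma_j=\sum_{\Lambda'}|S^{\Lambda'}|,$$
the sum being over the subgroups $p\Lambda\su\Lambda'\su\Lambda$ of index $p^j$
in $\Lambda$. Let $\nu$ be the number of points of $S$ whose stabilizer is
exactly $p\Lambda$, and let $g_j$ be the order of $GL_j(\mathbb{F}_p)$.

The character of $\iota[S]$ is $\sigma_0$.

The character of $T_j[S]$ is the sum over $\beta:\Lambda\to W_j$ of the number of
fixed points of $(\gamma,\beta)$ on $z_j\times\Map(W_j,S)$. Only surjective
$\beta$ contribute. For such $\beta$, a fixed map $f:W_j\to S$ is determined by
$f(0)$, which can be any point fixed by $\ker\beta$. Each possible kernel
belongs to $g_j$ surjections. So the character of $T_j[S]$ is $c_jg_j\sigma_j$.

For $\iota\Psi_h[S]$ we use Lemma \ref{inj} and \eqref{count}. A surjection
$\beta:\Lambda\to W_h$ has kernel $p\Lambda$, and a map $f:W_h\to S$ fixed by
$(\gamma,\beta)$ is injective iff the stabilizer of $f(0)$ is exactly
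$p\Lambda$. There are thus $g_h\nu$ such pairs $(\beta,f)$, and they form
$g_h\nu/p^h$ orbits of $W_h$. So the character of $\iota\Psi_h[S]$ is
$c_hg_h\nu/p^h$.

The M\"obius function of the lattice of subspaces of $\mathbb{F}_p^i$, from
bottom to top, is $(-1)^ip^{i(i-1)/2}$. M\"obius inversion on the subgroups of
$\Lambda/p\Lambda$ therefore gives
$$\nu=\sum_{j=0}^h(-1)^{h-j}p^{(h-j)(h-j-1)/2}\,\sigma_j.$$
The coefficients do not depend on $l$ or $\gamma$, and that of $\sigma_0$ is
non-zero. Clearing denominators completes the proof.
\end{proof}

\begin{lemma}\label{van}
Let $A$ be a finite pointed complex such that $\widetilde E^*(A)$ is annihilated
by a power of $\mm$. Then for all sufficiently large $s$, the operations
$T_1,\dots,T_h$ vanish on $\tw(\Sigma^sA)$.
\end{lemma}

\begin{proof}
Say $\mm^b\widetilde E^*(A)=0$. Let $W=W_j$ and write $\R[W]=\R\oplus U$. Then
$2U$ is a complex representation of positive dimension, and so its Euler class
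$\epsilon$, normalized to have degree 0, lies in the augmentation ideal of
$R_j$. By (E1) there is an $l$ with $\epsilon^l\in\mm^bR_j$.

Let $s\geq2l$, and write $X=\Sigma^sA=S^{2l}\wedge X'$. For $x\in\tw(X)$, the
class $N_W(x)$ is the composite of the diagonal $X\to X^{\wedge W}$ with the
smash power of $x$. The diagonal factors through the inclusion
$$X=S^{2l}\wedge X'\ \longrightarrow\ (S^{2l})^{\wedge W}\wedge X'
=S^{2lU}\wedge X.$$
By the Thom isomorphism, $\iota N_W(x)$ is then $\epsilon^l$ times an element of
$\widetilde E^0(X)\otimes_{E^0}R_j$. This module is annihilated by $\mm^b$, so
$\iota N_W(x)=0$ and $T_j(x)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{big}]
Choose $P$ as in (E3), with $i_0$ so large that $p^{i_0}$ does not divide
$(p^ad_0)^{2^h}$. Let $P^*$ be the Spanier--Whitehead dual of $P$, and let
$x_0:P^*\to S^0$ be dual to the bottom cell. Then $\iota x_0$ is the generator
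of $E^0(P^*)=E_0(P)$, and so has additive order $p^{i_0}$. The spectrum $P^*$ is
also of type $h$. Let $v:\Sigma^\delta P^*\to P^*$, $\delta>0$, be a self map as
in (E3).

For some $s_0$, $\Sigma^{s_0}P^*$ is the suspension spectrum of a complex $A$
with $2^h$ cells besides the base point. For large $i$ let
$$X_i=\Sigma^{i\delta-s_0}A,\qquad x_i=x_0\circ v^i\in\tw(X_i).$$
Since $v$ is an isomorphism in $E$-cohomology, $\iota x_i$ also has order
$p^{i_0}$. By Lemmas \ref{mob} and \ref{van}, for all sufficiently large $i$,
\begin{equation}\label{scalar}
d\cdot\iota\Psi_h(x)=d_0\,\iota(x)\qquad\text{for all }x\in\tw(X_i).
\end{equation}

Fix such an $i$. We claim that $p^a\Psi_h$ is non-zero on the $p$-torsion of
$\pi^s_m$ for some $m$ which is the dimension of a cell of $X_i$. These
dimensions are within a fixed distance of $i\delta$, so the claim implies the
proposition.

Suppose the claim fails. As $\Psi_h$ is additive, it acts on
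$\tw(\cdot)\otimes\Z_{(p)}$, and we work in these groups. Let $B\su B'$ be
subcomplexes of $X_i$ with $B'/B=S^m$. If a class $x$ vanishes on $B$ then
$x|_{B'}$ is pulled back from $S^m$, and so by naturality $p^a\Psi_h(x)$
vanishes on $B'$. Adding the cells one at a time, we get
$(p^a\Psi_h)^{2^h}(x_i)=0$. Applying \eqref{scalar} $2^h$ times gives
$(p^ad_0)^{2^h}\iota x_i=0$, which contradicts the choice of $i_0$.
\end{proof}

\section{James--Hopf Invariants and Reparametrized Embeddings}\label{E}

We first relate $\Psi_h$ to multiple points.

\begin{lemma}\label{fac}
Let $r=p^h$ and $k\geq1$. There is a stable map $\tau:D^k_r\to S^k$ and a
positive integer $b$ such that $\tau_*j_r=b\Psi_h$ on $\pi^s_m$ for all $m$.
\end{lemma}

\begin{proof}
Embed $W=W_h$ in $\Sigma_r$ by its action on itself, so that
$\rho|_W=\R[W]=\R\oplus U$. The unit sphere $S(kU)$ is a finite $W$-complex all
of whose isotropy groups are proper. Since $z_h$ restricts to zero on these
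groups, induction over the cells shows that some power $z_h^l$ is zero in the
equivariant stable cohomotopy of $S(kU)$. By the cofibration
$S(kU)_+\to S^0\to S^{kU}$, the class $z_h^l$ extends to a stable $W$-map
$y:S^{kU}\to S^0$. We have $z_h^l=bz_h$ with $b=c_h^{l-1}$. Let $\tau$ be the
composite
$$D^k_r=(S^{k\rho})_{h\Sigma_r}\longrightarrow(S^k\wedge S^{kU})_{hW}
\xrightarrow{\ 1\wedge y\ }S^k\wedge BW_+\longrightarrow S^k,$$
where the subscripts denote homotopy orbits, the first map is the transfer and
the last is the projection. On the zero section $S^k\wedge(B\Sigma_r)_+$, the
map $\tau$ is the transfer to $BW$ followed by the class of the virtual
covering $EW\times_Wbz_h$.

Writing $\omega(X)=[S^k\wedge X_+,QS^k]$, we obtain an operation
$\tau_*j_r:\omega\to\omega$. It is additive, since it is induced by a self map
of $QS^k$ and $S^k\wedge X_+$ is a suspension. We evaluate it on a covering
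$Y\su X\times\R^\infty$. The class $[Y]$ is represented by the map sending
$(s,x)$ to the configuration $Y_x$ with all labels equal to $s$. Let
$C\to X$ be the covering of $r$-element subsets of the fibres of $Y$. By the
definition of $j_r$, the stable map $j_r[Y]$ is the composite
$$S^k\wedge X_+\to S^k\wedge C_+\to S^k\wedge(B\Sigma_r)_+\to D^k_r$$
of the transfer, the classifying map and the zero section. The pullback of
$BW\to B\Sigma_r$ to $C$ is $\Inj(W,Y)/W$. Therefore, by Lemma \ref{inj},
$$\tau_*j_r[Y]=[\Inj(W,Y)\times_Wbz_h]=b\Psi_h[Y].$$
By Lemma \ref{det} the operations $\tau_*j_r$ and $b\Psi_h$ are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hopf}]
(1) Let $f$ be a self-transverse framed immersion and let $0<i<r$. The transfer
of $[\Delta_r(f)]$ to the Thom space of $k\rho$ over
$B(\Sigma_i\times\Sigma_{r-i})$ is represented by the manifold $\Delta'$ of pairs
$(T,T')$ of disjoint sets, of sizes $i$ and $r-i$, with
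$T\cup T'\in\Delta_r(f)$. Let $f'$ be obtained by pushing $f$ slightly along the
first vector of the framing. A sheet of $f$ does not meet its own push-off. So
the transverse intersection of $\Delta_i(f)$ and $\Delta_{r-i}(f')$ is a copy of
$\Delta'$, with the same normal structure. Translating $f'$ far away, we see
that this intersection is null-bordant.

The transfer followed by the projection back to $D^k_r$ induces multiplication
by $\binom ri$ in homology. It is thus an equivalence at any prime $\ell$ not
dividing $\binom ri$. If $r$ is not a prime power then for each prime $\ell$
there is such an $i$, namely the highest power of $\ell$ dividing $r$. So
$[\Delta_r(f)]$ vanishes at every prime.

(2) Let $r=p^h$, let $b$ be as in Lemma \ref{fac}, and let $h'=\max(h,2)$. By
Proposition \ref{big}, for a syndetic set of $m$ there is a $p$-torsion class
$\alpha\in\pi^s_m$ with $p^ab\Psi_{h'}(\alpha)\neq0$. Suppose
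$j_r(N\alpha+\beta)=0$ with $\beta\in\imJ$. Passing to $p$-primary components,
we may assume that $\beta$ is $p$-torsion. By Lemma \ref{fac},
$\Psi_h(b(N\alpha+\beta))=0$. If $h=1$ then $b(N\alpha+\beta)=0$ by
Lemma \ref{kp}. So in all cases $\Psi_{h'}(b(N\alpha+\beta))=0$. By
Lemma \ref{killJ} this says that $Nb\Psi_{h'}(\alpha)=0$, and so $p^a$ divides
$N$.
\end{proof}

We now return to embeddings. The image of $J$ appears in Theorem \ref{hopf}
because it accounts for the freedom in choosing a regular homotopy:

\begin{lemma}\label{loop}
If $H_t$ and $G_t$ are regular homotopies from the embedding $e$ to the
embedding $e'$, then $\alpha(H_t)-\alpha(G_t)\in\imJ$.
\end{lemma}

\begin{proof}
The class $\alpha$ is additive under concatenation, since the two middle caps
are parallel and oppositely oriented, and so cancel by a bordism. Following
both $H_t$ and $G_t$ by the reverse of $G_t$, we see that it is enough to show
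$\alpha(H_t)\in\imJ$ when $e'=e$.

In this case $\widehat H$ is an immersion of the manifold
$V=\partial(M^0(e)\times[0,1])$, which is also embedded in $\R^{n+2}$. Let
$\phi_t(x):T_xF\oplus\R\to\R^{n+1}$ be the isomorphism given by $dH_t$ and the
positive unit normal. Then $\xi(x,t)=\phi_0(x)\phi_t(x)^{-1}$ is the identity
for $t=0,1$, and so defines a pointed map
$$\xi:\Sigma F_+\to GL^+_{n+1}(\R)\simeq SO(n+1).$$
In the differential of the track we may shrink the term $\partial H_t/\partial t$
to zero. This shows that the stable normal framing of $V$ given by $\widehat H$
is obtained from that given by the embedding, by twisting with $\xi\circ\pi$.
Here $\pi:V_+\to\Sigma F_+$ collapses the two caps to the base point.

Let $c_V:S^{n+2}\to\Sigma V_+$ and $c_e:S^{n+1}\to\Sigma F_+$ be the collapse
maps of the embedded hypersurfaces $V$ and $e(F)$. The class of the twisted
framing is the pullback of $\langle\xi\circ\pi\rangle\in\omega(V)$ under the
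stable map $c_V$. The pullback of $1$ is zero, since the embedded $V$ bounds.
Finally $\Sigma\pi\circ c_V$ is the collapse onto a neighborhood of
$e(F)\times(0,1)$, and so it is $\pm\Sigma c_e$. Therefore
$$\alpha(H_t)=\pm\,c_e^*\big(\langle\xi\rangle-1\big)=\pm J(\xi\circ c_e).
\qedhere$$
\end{proof}

\begin{lemma}\label{real}
Let $n\geq5$, let $\alpha\in\pi^s_{n+1}$, and let $e:F\to\R^{n+1}$ be an
embedding. There is a diffeomorphism $g$ of $F$, supported in a disc, and a
regular homotopy $H_t$ from $e$ to $e\circ g$, with
$\alpha(H_t)\in8\alpha+\imJ$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the group of isotopy classes of diffeomorphisms of $D^n$ which
are the identity near the boundary. Cutting $S^{n+1}$ along an $n$-disc and
regluing by $g$ gives a homotopy sphere $S_g$. By the $h$-cobordism theorem and
[C], $g\mapsto S_g$ is an isomorphism from $\Gamma$ to the group $\Theta_{n+1}$
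of homotopy spheres. By [KM] this group is finite, the stable framings of a
homotopy sphere represent one coset of $\imJ$, and the resulting homomorphism
$\Theta_{n+1}\to\pi^s_{n+1}/\imJ$ has image of index at most 2. Choose
$g_0\in\Gamma$ mapping to $2\alpha$ and let $g=g_0^4$.

The derivative defines a homomorphism $\Gamma\to\pi_n(SO(n+1))$. The target is
an extension of $\pi_n(SO)$ by the cyclic group generated by the tangent bundle
of $S^{n+1}$, and each of these two groups is $0$, $\Z/2$ or $\Z$. So its
torsion is annihilated by 4, and $g$ maps to zero. By Smale's theorem [Sm], the
inclusion $D^n\su\R^{n+1}$ is regularly homotopic to its composition with $g$,
relative to a neighborhood of the boundary. Choose an open set in $\R^{n+1}$,
diffeomorphic to $\R^{n+1}$, in which $e(F)$ appears as $\R^n$. Performing this
regular homotopy there, we obtain a regular homotopy $H_t$ from $e$ to
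$e\circ g$.

Let $V$ be as in the previous proof, and let $B\su V$ be a ball containing
$D^n\times[0,1]$ in its interior. The domain of $\widehat H$ is obtained from $V$
by replacing $B$ with a manifold $B'$, namely $B$ cut along $D^n\times1$ and
reglued by $g$. Outside $B'$ the immersion $\widehat H$ coincides with the
embedding of $V$, whose class is zero. So $\alpha(H_t)$ is the class of a framing
of $B'\cup(-B)=\pm S_g$. Replacing $g$ by $g^{-1}$ if necessary, it lies in
$8\alpha+\imJ$.
\end{proof}

We can now complete the proof of Theorem \ref{main}. Part (1) follows from
Definition \ref{qr} and Theorem \ref{hopf}(1). For part (2), apply
Theorem \ref{hopf}(2) with $k=1$ and with $a+3$ in place of $a$. For a syndetic
set of $n\geq 5$ we obtain a class $\alpha\in\pi^s_{n+1}$. Given $e$, let $g$ be
as in Lemma \ref{real}, so that (a) holds. By Lemma \ref{loop}, every regular
homotopy $H_t$ from $e$ to $e\circ g$ has $\alpha(H_t)=8\alpha+\beta$ for some
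$\beta\in\imJ$. If $N$ is the order of $j_r\alpha(H_t)$ then
$j_r(8N\alpha+N\beta)=0$. So $p^{a+3}$ divides $8N$, and $p^a$ divides $N$. This
proves (b). It also shows that $j_r\alpha(H_t)\neq0$ whether or not $H_t$ is
generic, which proves (c).

We end with an application in higher codimension, where no assumption on the
normal bundle is needed: \emph{for every prime $p$ and all $k$ and $r$, there is
a homotopy sphere of $p$-power order, all of whose immersions into Euclidean
space in codimension at most $k$ have an $r$-fold point.} We may assume that
$k\geq2$ and that $r$ is a power of $p$. For $m>2k$ the group $\pi_{m-1}(SO(k))$
is finite. By the exponent theorems for spheres of James [J] and Toda [T],
applied to the fibrations $SO(i-1)\to SO(i)\to S^{i-1}$, its $p$-torsion is
annihilated by some $p^a$ independent of $m$. Take $\alpha\in\pi^s_m$, with $m$
large, from Theorem \ref{hopf}(2) with $a+2$ in place of $a$. Let
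$M\in\Theta_m$ be of $p$-power order and map to $2\alpha$ modulo $\imJ$. Suppose
$M$ has an immersion into $\R^{m+k}$ without $r$-fold points. We may take it to
be self-transverse. Let $N$ be the order of its normal bundle in
$\pi_{m-1}(SO(k))$. Since $k\geq2$, we can join $N$ disjoint translates of the
immersion by thin tubes, respecting orientations and creating no new multiple
points. This gives an immersion of the connected sum of $N$ copies of $M$, with
trivial normal bundle and without $r$-fold points. So $j_r(2N\alpha+\beta)=0$
for some $\beta\in\imJ$. But $p^{a+2}$ does not divide $2N$, which contradicts
the choice of $\alpha$.

\end{document}
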